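\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The Hall region of joint Lagrange spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Hall's theorem, every $t\ge6$ is the Lagrange value of a real number. We determine which values can be prescribed simultaneously on $k$ M\"obius images of one number. Let $D(t)$ be the dimension of the set of numbers with Lagrange value at most $t$. For all pairwise incommensurable M\"obius maps, every vector in $[6,\infty)^k$ with $\sum(1-D(t_i))<1$ is attained, and the constant $1$ is optimal. The main tool is an extension of Hall's theorem on Cantor sets: any number of continued fraction Cantor sets have stable intersections once their codimensions add up to less than one. Neither thickness nor genericity is assumed.
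\end{abstract}
\maketitle

\section{Introduction}

\subsection{The classical Hall ray}
For an irrational $\alpha=[a_0;a_1,\dots]$, the \emph{Lagrange value} is
\[
L(\alpha)=\limsup_{n\to\infty}\frac1{n\|n\alpha\|}=\limsup_{n\to\infty}\lambda_n,\qquad
\lambda_n=[a_n;a_{n+1},\dots]+[0;a_{n-1},\dots,a_1].
\]
Let $E_N\subset[0,1]$ be the set of irrationals with partial quotients at most $N$. Hall \cite{Hall} showed that $E_4+E_4$ is an interval of length greater than one. It follows that $L$ takes every value in $[6,\infty)$.

We write $\dim$ for Hausdorff dimension and put $D(t)=\dim\{L\le t\}$. This function is continuous \cite{Mor}, and Hensley's estimate of $\dim E_N$ \cite{Hen} gives $1-D(t)\sim6/(\pi^2t)$.

\subsection{A brief history of the simultaneous problem}
Hall's theorem says that two copies of a Cantor set meet. Cassels \cite{Cas} passed to $k$ copies: given $\beta_1,\dots,\beta_k$, he found $\alpha$ making all the $\alpha+\beta_i$ badly approximable, with a constant of order $k^2$. Davenport \cite{Dav} and Schmidt \cite{Sch} treated more general maps, and quantitative forms of Schmidt's game are developed in \cite{BFS}. These methods need sets with small gaps, and they do not reach the threshold suggested by dimension.

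For two regular Cantor sets, Moreira and Yoccoz \cite{MY} reached that threshold after a generic perturbation, which is not available for continued fractions. Without perturbation there are results on the dimension of sums \cite{HS} and on absolute continuity \cite{ARW}. For the present state of the search for intervals below Hall's ray, see \cite{EMM,Yam}. We know of no earlier existence theorem at the dimension threshold for three or more given sets in a given position.

\subsection{The Hall region}
Call $h_1,\dots,h_k\in\mathrm{PGL}(2,\RR)$ \emph{incommensurable} if $h_ih_j^{-1}\notin\mathrm{PGL}(2,\mathbb Q)$ for $i\ne j$. For translations $z\mapsto z+\beta_i$, this means that all differences $\beta_i-\beta_j$ are irrational. The \emph{joint Lagrange spectrum} is the set of finite vectors $(L(h_1\alpha),\dots,L(h_k\alpha))$. Throughout, $k\ge2$.

\begin{thm}[Hall region]\label{A}
For all incommensurable $h_1,\dots,h_k$, the joint Lagrange spectrum contains
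\[
\Bigl\{(t_1,\dots,t_k)\in[6,\infty)^k:\ \sum_i\bigl(1-D(t_i)\bigr)<1\Bigr\}.
\]
For almost every $k$-tuple of translations, it contains no vector with $\sum(1-D(t_i))>1$.
\end{thm}

Thus the largest diagonal ray common to all these spectra starts at $(6/\pi^2+o(1))k$. If we ask only for upper bounds, the restriction $t_i\ge6$ disappears.

\begin{thm}[Codimensions add]\label{B}
Let each $X_i$ be either a set $\{L\le t_i\}$ or the set of irrationals whose partial quotients are eventually at most $N_i$. Put $d=1-\sum(1-\dim X_i)$. If $d>0$, then for all incommensurable $h_1,\dots,h_k$,
\[
\dim\bigl(h_1^{-1}X_1\cap\dots\cap h_k^{-1}X_k\bigr)\ge d.
\]
For almost every $k$-tuple of translations, equality holds if $d>0$, and the intersection is empty if $d<0$.
\end{thm}

The dimensions of $E_2,\dots,E_5$ are $0.531\ldots$, $0.705\ldots$, $0.788\ldots$ and $0.836\ldots$ \cite{Jen}. This gives the following.

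\begin{cor}
Let $(k,N)$ be $(2,2)$, $(3,3)$, $(4,4)$, $(5,5)$ or $(6,5)$. Any $k$ reals with irrational differences have a common translate whose partial quotients are all eventually at most $N$. In none of these cases can $N$ be lowered.
\end{cor}

We do not treat the critical case $d=0$ or commensurable maps.

\subsection{Stable intersections of many Cantor sets}
For a word $w=a_1\dots a_n$ of even length, let $\phi_w(z)=[0;a_1,\dots,a_n+z]$. This map belongs to $\Gamma=\mathrm{PSL}(2,\ZZ)\subset G=\mathrm{PSL}(2,\RR)$. An \emph{alphabet} is a finite set $S$ of at least two words of the same even length. Let $S^*$ be the set of their finite concatenations, and $\KK(S)\subset[0,1]$ the Cantor set given by the infinite ones.

A \emph{configuration} is a point $x=(g_2,\dots,g_k)\in G^{k-1}$, and we always set $g_1=\mathrm{id}$. A tuple of words $\gamma=(w_1,\dots,w_k)$ renormalizes $x$ to
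\[
x\gamma=(\phi_{w_1}^{-1}g_i\phi_{w_i})_{i\ge2}.
\]
This operation preserves Haar measure and incommensurability.

\begin{thm}[Stable intersections]\label{C}
Let $S_1,\dots,S_k$ be alphabets, $\KK_i=\KK(S_i)$, and $0<\varepsilon<d:=1-\sum(1-\dim\KK_i)$. There is a non-empty, relatively compact open set $U\subset G^{k-1}$ such that:
\begin{enumerate}
\item[(a)] $\dim\bigcap_ig_i\KK_i\ge d-\varepsilon$ for every $x\in U$;
\item[(b)] for every incommensurable $x\in U$ and all words $z_1,\dots,z_k$ of even length, there is $\gamma\in\prod_iS_i^*z_iS_i^*$ with $x\gamma\in U$.
\end{enumerate}
\end{thm}

\subsection{Some ideas in the proofs}
As in \cite{MY}, we look for an infinite bounded sequence of renormalizations. We follow a whole population of them. A Marstrand-type estimate and Dolgopyat's method show that a configuration has many good descendants unless it lies in an exceptional set of smaller dimension. On the other hand, a population which has grown at the expected rate for long enough has almost full dimension. It therefore mostly avoids the exceptional set, and continues to grow.

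Raising dimension by sum--product estimates is an idea from \cite{BFLM,LM,BH}, and inequality \eqref{heat} below is an entropy form of the subcritical multislicing estimate of B\'enard and He. For $k\ge3$ there is a further obstacle. The linearized dynamics preserves $\mathfrak{sl}_2\otimes W$ for every subspace $W\subset\RR^{k-1}$, and no linear argument prevents the population from being tangent to such a space. A second order computation shows that $W$ must then be closed under coordinatewise multiplication, which we exclude by arithmetic.

\subsection*{Structure of the paper}
Section~\ref{s2} deduces Theorems~\ref{A} and~\ref{B} from Theorem~\ref{C}. Sections~\ref{s3} and~\ref{s4} contain the counting estimates. Theorem~\ref{C} is proved in Section~\ref{s5}, using a spreading property which is established in Section~\ref{s6}. The Appendix contains a lemma of additive combinatorics.

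\section{Hall's argument for several numbers}\label{s2}
We use two facts from \cite[Lemma 2 and the proof of Theorem 1]{Mor}, valid for $t>3$.
\begin{itemize}
\item The set $\{L<t\}$ is covered by countably many M\"obius images of a set of upper box dimension $D(t)$.
\item There are finite sets of words $B$, with $\dim\KK(B)$ arbitrarily close to $D(t)$, such that $\lambda_n\le t'<t$ along all bi-infinite concatenations, for some $t'=t'(B)$.
\end{itemize}
Keeping only the concatenations of one suitable large even length, we may take $B$ to be an alphabet. Since $-\alpha$ and $\alpha$ have the same tail, we may also assume $h_i\in G$.

\begin{lemma}\label{ratner}
If the $h_i$ are incommensurable and $U\subset G^{k-1}$ is open and non-empty, there are $a_i\in\Gamma h_i$ with $(a_1a_i^{-1})_{i\ge2}\in U$.
\end{lemma}
\begin{proof}
It suffices to show that the orbit of $(\Gamma h_i)_i$ under the diagonal copy of $G$ is dense in $(\Gamma\backslash G)^k$. By Ratner's theorem \cite{Rat}, its closure is a finite volume orbit of a connected group containing the diagonal. If this group is proper, two of its coordinates $i,j$ coincide. Then $h_i^{-1}\Gamma h_i\cap h_j^{-1}\Gamma h_j$ is a lattice, so $h_ih_j^{-1}$ is rational.
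\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Choose $\KK_i\subset X_i$ of almost full dimension, and apply Theorem~\ref{C}(a) and Lemma~\ref{ratner}. The set $\bigcap a_i^{-1}\KK_i$ lies in $\bigcap h_i^{-1}X_i$, which gives the lower bound.

By the first fact above and the continuity of $D$, we have $\dim\prod X_i\le k-1+d$. So almost every line parallel to $(1,\dots,1)$ meets $\prod X_i$ in dimension at most $d$ if $d>0$, and misses it if $d<0$.
\end{proof}

\begin{lemma}\label{shield}
For $t\ge6$ there are alphabets $S$, with $\dim\KK(S)$ arbitrarily close to $D(t)$, such that $\lambda_n<t$ at every position of a word of $S$, whatever digits surround that word.
\end{lemma}
\begin{proof}
Take $B$ as above. As $D(t)\ge\dim E_4$, we may assume $\dim\KK(B)>\dim E_2$. Some prefix $u$ of an element of $\KK(B)$ can be continued by three digits $a<c<b$. Otherwise the tree of prefixes would embed in that of $E_2$ without increasing any digit, giving $\dim\KK(B)\le\dim E_2$.

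Follow a left-infinite concatenation of $B$ by $uc111\dots$. Up to the end of $u$, each $\lambda_n$ lies between its values for the continuations by $a$ and by $b$. At $c$ it is smaller than it would be at $b$, and afterwards it is less than $3$. The reversed alphabet has the same dimension, and provides a similar word $c'u'$ for the left side. Take $S=\{1^jc'u'\,v\,uc1^{j'}:v\in B^N\}$, with $j,j'$ large and giving even length, and then $N$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The second assertion follows from Theorem~\ref{B} for rational $t_i$ and the continuity of $D$.

For the first, choose $S_i$ by Lemma~\ref{shield} so that $d>0$. By Hall's theorem, $t_i=a+[0;b_1,b_2,\dots]+[0;c_1,c_2,\dots]$ with all $b_j,c_j\le4$. Put $z_{i,n}=c_n\dots c_1ab_1\dots b_{n+1}$. Start from the configuration $(a_1a_i^{-1})\in U$ of Lemma~\ref{ratner}, and apply Theorem~\ref{C}(b) with $(z_{i,n})_i$ for $n=1,2,\dots$ in turn. This produces $k$ infinite words, with values $u_1,\dots,u_k$.

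The renormalized configurations stay bounded, so $a_i^{-1}u_i$ is a number $\alpha$ independent of $i$ (see \S\ref{words}). In the $i$-th word, the values at the central digits $a$ tend to $t_i$. The other values in $z_{i,n}$ are below $6$, and the remaining ones are below $t_i$. Hence $L(h_i\alpha)=L(u_i)=t_i$.
\end{proof}

\section{Renormalization}\label{s3}
Fix the alphabets of Theorem~\ref{C}. Put $q=k-1$ and $d_i=\dim\KK_i$, so that $\sum d_i=q+d$. Let $\mu$ be the product of the normalized Hausdorff measures on the $\KK_i$; it is Ahlfors regular. Tuples $\gamma$ belong to $\prod S_i^*$ unless we say otherwise. Cubes in $G^q$ are taken in fixed algebraic charts.

\subsection{Words and branches}\label{words}
Write
\[
\phi_w(z)=\xi_w+|w|\,\pi_{\theta_w}(z),\qquad\pi_\theta(z)=\frac z{1+\theta z}.
\]
Here $|w|$ is the inverse square of the denominator of $\xi_w$, and $|vw|\asymp|v||w|$. The reversed word $\bar w$ satisfies $|\bar w|=|w|$, $\xi_{\bar w}=\theta_w$ and $\iota\phi_{\bar w}\iota=\phi_w^{-1}$, where $\iota(z)=-1/z$. So conjugation by $\iota$ turns backward renormalization into forward renormalization for the reversed alphabets, which have the same dimensions.

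The \emph{scales} and \emph{offsets} of $(x,\gamma)$ are
\[
\sigma_i=|w_i|g_i'(\xi_{w_i})/|w_1|,\qquad\tau_i=(g_i\xi_{w_i}-\xi_{w_1})/|w_1|.
\]
Let $x$ range over a compact set and let $|w_1|$ be small. If $\sigma_i^{\pm1}$ and $\tau_i$ are bounded, Taylor's formula gives
\begin{equation}\label{aff}
\pi_{\theta_{w_1}}(x\gamma)_i\,\pi_{\theta_{w_i}}^{-1}=(z\mapsto\sigma_iz+\tau_i)+O(|w_1|).
\end{equation}
Conversely, they are bounded if $x\gamma$ is. To see this, compare norms in $g_i\phi_{w_i}=\phi_{w_1}(x\gamma)_i$, and evaluate at a point of $[0,1]$ which $(x\gamma)_i$ sends far from the pole of $\phi_{w_1}$.

A word $w\in S_i^*$ is \emph{$t$-stopped} for $x$ if $g_i\phi_w[0,1]$ has length at most $e^{-t}$ and no proper prefix in $S_i^*$ has this property. A \emph{$t$-branch} of $x$ is a tuple of $t$-stopped words such that each $g_i\phi_{w_i}[0,1]$ is within $e^{-t}$ of $\phi_{w_1}[0,1]$. One word of a branch determines the others up to $O(1)$ choices, and a $(t+t')$-branch extends a $t$-branch.

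By \eqref{aff}, there is a compact semialgebraic set $\cX_0\subset G^q$ such that $x\gamma\in\cX_0$ whenever $x\in\cX_0$ and $\gamma$ is a $t$-branch with $t$ large. We take $\cX_0$ to be a neighbourhood of all tuples of translations by at most $2$, and fix a compact semialgebraic neighbourhood $\cX$ of $\cX_0$. Define
\begin{align*}
b_t(x)&=e^{-dt}\,\#\{t\text{-branches of }x\},\\
n_t(x)&=e^{-dt}\,\#\{\gamma:\ x\gamma\in\cX,\ |t+\log|w_1||\le C_0\}.
\end{align*}
Define $n_t^-$ like $n_t$, with $x\gamma^{-1}$ in place of $x\gamma$. We choose $C_0$ so that, for $|t'-t|\le1$, the size condition holds for $t'$-branches and for the part of a $2t'$-branch following its $t'$-branch.

\subsection{Two estimates}
\begin{lemma}\label{renew}
There are $\beta,T_0>0$ with the following property. Let $u$ be a word of even length, $v\in S_i^*$ non-empty, $T\ge T_0$ and $e^{-\beta T}\le\rho\le1$. Then
\[
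\#\Bigl\{w\in S_i^*:\ \Bigl|T+\log\frac{|uwv|}{|u||v|}\Bigr|\le\rho\Bigr\}\asymp\rho e^{d_iT}.
\]
\end{lemma}
\begin{proof}
The ratio equals $(\pi_{\theta_u}\phi_w)'(\xi_v)$. The sum of its $s$-th powers is $(1-\mathcal L_s)^{-1}\bigl((\pi_{\theta_u}')^s\bigr)(\xi_v)$, where $\mathcal L_sF=\sum_{w\in S_i}(\phi_w')^sF\circ\phi_w$. The derivative of $\log\phi_w'$ is $-2\theta_w/(1+\theta_wz)$, and the $\theta_w$ have more than one limit point. This is Naud's non-local integrability condition.

By the Dolgopyat estimate \cite[Theorem 2.3]{Naud} and the Ruelle--Perron--Frobenius theorem, the resolvent on $C^1$ continues to a half-plane $\operatorname{Re}s>d_i-\beta'$. It has polynomial growth there, and its only pole is a simple one at $d_i$. The residue of our sum is bounded above and below. Laplace inversion with smooth minorants and majorants of the window gives a main term $\asymp\rho e^{d_iT}$ and an error $O(\rho^{-C}e^{(d_i-\beta'/2)T})$.
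\end{proof}

Fix $0\le\chi\in C_c^\infty(\RR^q)$ with $\int\chi=1$ and $\chi(0)>0$. For a measure $\nu$ on $[-1,2]^k$ put
\[
F_r^\nu(x)=r^{-q}\int\chi\bigl((g_iu_i-u_1)_{i\ge2}/r\bigr)\,d\nu(u).
\]
The next lemma is the usual Fourier proof of Marstrand's theorem.

\begin{lemma}\label{mar}
Suppose that all balls of radius $r$ have $\nu$-measure $O(r^{q+d}+b)$, for every $r$. Then for $r'\le r\le1$,
\[
\|F_r^\nu-F_{r'}^\nu\|_{L^2(\cX)}^2=O\bigl(r^d+b\,r'^{-q}\bigr).
\]
\end{lemma}
\begin{proof}
It suffices to integrate over $g_i=s_ig_i^0+t_i$ with $(s_i,t_i)$ near $(1,0)$, uniformly in $x^0$. Only points with all $g_i^0u_i$ bounded contribute. Their image measure $\nu'$ under $(g_i^0)_i$ satisfies the same hypothesis as $\nu$.

Up to sign conventions, the Fourier transform of $F_r^\nu$ in $t$ is $\hat\chi(r\zeta)\hat\nu'(-\sum\zeta_i,s_2\zeta_2,\dots,s_k\zeta_k)$. Averaging the Lebesgue measures of these hyperplanes over $s$ gives at most $C|z|^{-1}dz$ on $\RR^k$. Also
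\[
\int_{|z|\asymp2^j}|\hat\nu'(z)|^2|z|^{-1}dz\le C2^{jq}\sup_u\nu'(B(u,2^{-j}))\le C(2^{-jd}+2^{jq}b).
\]
The multiplier $\hat\chi(r\zeta)-\hat\chi(r'\zeta)$ is $O(\min(1,r|\zeta|))$ and decays rapidly beyond $1/r'$. Now sum over $j$.
\end{proof}

Hence $F_r=F_r^\mu$ converges in $L^2(\cX)$ to a function $f$. On almost every family of translates of a configuration, $f$ is the density of the corresponding projection of $\mu$. The reversed alphabets give $F_r^-\to f^-$ in the same way. Ahlfors regularity gives $b_t\ge cF_{ce^{-t}}$ and $n_t\le CF_{Ce^{-t}}$. So on $\cX_0$,
\begin{equation}\label{dens}
f/C_1-e_t\le b_t\le n_t\le C_1f+e_t,\qquad n_t^-\le C_1f^-+e_t,\qquad\|e_t\|_2=O(e^{-dt/2}).
\end{equation}
Splitting a $2t$-branch in two gives
\begin{equation}\label{split}
b_{2t}(x)\le e^{-dt}\sum_{\gamma\ t\text{-branch}}n_t(x\gamma).
\end{equation}
Integration yields $\int_{\cX_0}b_{2t}\le\int_{\cX_0}n_tn_t^-$. Since $\int_{\cX_0}f>0$, it follows that $\int_{\cX_0}ff^->0$.

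\section{Good configurations}\label{s4}
Put $C_2=2C_1^2$. Fix $0<c_0\le1/(2C_2)$ such that
\[
\mathcal Y=\{x\in\cX_0:\ f>2C_1c_0,\ f^->0\}
\]
has positive measure. We use three times, $m$, $M=Km$ and $R=\kappa^2M$. Here $\kappa$ is small, $K\ge2\kappa^{-2}$ is a fixed integer, and $m\to\infty$. Set
\[
\Omega=\{x\in\cX_0:\ c_0\le n_m\le m,\ \ n_m^-\le m,\ \ n_R\le C_2n_m,\ \ b_{2m}\ge n_m/C_2\}.
\]
Let $\psi=n_m$ on $\{x\in\cX_0\setminus\Omega:n_m\ge c_0\}$, and $\psi=0$ elsewhere. By \eqref{dens}, the measure of this set tends to $0$ and the functions $n_m^2$ are uniformly integrable. Thus $\|\psi\|_2\to0$. Likewise the measure of $\mathcal Y\setminus\Omega$ tends to $0$.

Moreover $\psi\le e^{Cm}$, and $\psi$ is locally constant off $e^{CR}$ algebraic hypersurfaces of bounded degree, which we call \emph{walls}. The $r$-neighbourhood of a wall has measure $O(r)$. Constants in exponents do not depend on $\kappa$ or $K$.

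\subsection{The exceptional set}
\begin{lemma}\label{exc}
There are $\kappa,\sigma,A>0$ such that the following holds for all fixed $K,C',\varepsilon_0$ and all large $m$. Let $\mathcal E$ be the set of $x\in\cX_0$ with
\[
e^{-dM}\sum_{\gamma:\ |M+\log|w_1||\le C'}\psi(x\gamma)>\varepsilon_0\bigl(1+n_R(x)\bigr).
\]
Then $\mathcal E$ is covered by $e^{(3qA-\sigma)M}$ cubes of side $e^{-AM}$.
\end{lemma}
\begin{proof}
Put $\rho=e^{-\kappa M}$ and $r=e^{-M/4}$. Multiplicative constants may depend on $K$ and $C'$. Fix cubes $Q',Q$ of side $\rho$. We count the $\gamma$ with $x\gamma\in Q$, for $x\in Q'$.

Let $v_i\in S_i^*$ be the shortest suffix of $w_i$ with $|v_i|\le\rho$. The backward offsets are bounded, so for every $y\in Q$ there are at most $C\rho^{-d}F_{C\rho}^-(y)$ possible tuples $(v_i)$. Fix one. By \eqref{aff}, the scales and offsets are now within $O(\rho)$ of fixed numbers $\sigma_i^0,\tau_i^0$.

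Consider all tuples with these suffixes, with all $|w_i|\asymp e^{-M}$, whose scales at the centre of $Q'$ are $\sigma_i^0+O(\rho)$. Let $\nu$ give mass $e^{-(q+d)M}$ to each of the corresponding points
\[
\bigl(\xi_{w_1},\ (\xi_{w_i}-|w_i|\tau_i^0/\sigma_i^0)_{i\ge2}\bigr).
\]
Our count is at most $Ce^{dM}\rho^qF_{C\rho e^{-M}}^\nu(x)$.

Take a product of cylinders of size $\asymp r$. In it there are $O((r\rho e^M)^{d_1})$ choices of $w_1$. Given $w_1$, each $|w_i|$ is prescribed up to a factor $1+O(\rho)$, so Lemma~\ref{renew} leaves $O(\rho(r\rho e^M)^{d_i})$ choices of $w_i$. Therefore $F_r^\nu\le C\rho^{2q+d}F_{Cr}$. Lemma~\ref{mar}, with $b=e^{-(q+d)M}$, gives $\|F_{C\rho e^{-M}}^\nu-F_r^\nu\|_2=O(e^{-dM/8})$ for small $\kappa$.

Let $\psi^+$ be equal to $\sup_Q\psi$ on each cube $Q$. There are $\rho^{-O(1)}$ choices of $Q$, $Q'$ and $(v_i)$. Summing over them, for small $\kappa$ we obtain
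\[
e^{-dM}\sum_\gamma\psi(x\gamma)\le CF_{Cr}(x)\int\psi^+F_{C\rho}^-+e(x),\qquad\|e\|_2\le e^{-dM/10}.
\]
We have $\psi^+=\psi$ off a set of measure $O(e^{CR}\rho)$. So $\|\psi^+\|_2\to0$ for small $\kappa$, and the integral tends to $0$. Also $F_{Cr}\le C_1n_R$ up to an error of norm $O(e^{-dR/2})$. By Chebyshev's inequality, $\mathcal E$ has measure $O(e^{-dR})$.

Finally, the boundary of $\mathcal E$ lies in $e^{CM}$ walls. Take $\sigma=d\kappa^2/2$ and $A=C+1$.
\end{proof}

\subsection{Avoiding rational configurations}
Call $x$ \emph{Diophantine} if
\begin{equation}\label{dio}
\dist(g_a^{-1}g_b,\Phi)\ge e^{-5m}(\det\Phi)^{-2}
\end{equation}
for all $a\ne b$ and all integer matrices $\Phi$ with $0<\det\Phi\le e^{m^2}$, regarded as points of $G$. This fails on a subset of $\cX_0$ of measure $o(1)$. Renormalization carries $\Phi$ to $\phi_{w_a}^{-1}\Phi\phi_{w_b}$, which has the same determinant.

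Two successive $m$-branches starting from $x$ form a \emph{bad pair} if, at the endpoint, some inequality \eqref{dio} fails and the distance in it is less than twice the corresponding distance at $x$. So if $x$ is Diophantine and the pair is not bad, the endpoint is Diophantine.

\begin{lemma}\label{bad}
Only $O(m^2)$ of the $m$-branches of $x\in\cX_0$ begin a bad pair.
\end{lemma}
\begin{proof}
At $x$, the relevant matrix $\Phi$ is within $Ce^{-3m}(\det\Phi)^{-2}$ of $g_a^{-1}g_b$. There is at most one such point of $G$ for each dyadic range of determinants. Write $g_a^{-1}g_b=\exp(Y)\Phi$, viewing $Y\in\mathfrak{sl}_2$ as a quadratic vector field on $\RR$. Renormalization pulls $Y$ back by $\phi_{w_a}$, so a bad pair has $|Y(\xi_{w_a})|\le Ce^{-2m}\|Y\|$ with $Y\ne0$. This confines $\xi_{w_a}$ to two intervals of length $O(e^{-m})$, leaving $O(1)$ choices for the first branch.
\end{proof}

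A \emph{path} is a sequence $x_{j+1}=x_j\gamma_j$ in $\cX_0$, where $\gamma_j$ is an $m$-branch of $x_j$. It is \emph{regular} if $n_m,n_m^-\le m$ at all its points and every second point is Diophantine. The next result is proved in Section~\ref{s6}.

\begin{prop}[Spreading]\label{spread}
Let $\eta>0$, let $K'$ be large in terms of $\eta$, put $J=\lceil K'\rceil^2$, and let $m$ be large. Then the endpoints of any $e^{dJm-m}$ regular paths of length $J$ with a common origin meet at least $e^{(3q-\eta)K'm}$ cubes of side $e^{-K'm}$.
\end{prop}

\section{Proof of the stable intersection theorem}\label{s5}
Fix $\eta<\sigma/A$, and $K$ so large that Proposition~\ref{spread} applies with $K'=AK$. Put $c=c_0/2$. Choose $\varepsilon_0$ small in terms of these constants, and finally $m$ large.

By invariance of Haar measure, for fixed $j$ the integral over $x_0\in\cX_0$ of
\[
\Psi_j(x_0)=e^{-djm}\sum_{\text{paths of length }j}\psi(x_j)
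\]
is at most $C_j\int\psi F^-_{C_je^{-jm}}=o(1)$. Let $U$ be the interior of the set of Diophantine $x_0\in\Omega$ with $\Psi_j(x_0)\le\varepsilon_0$ for all $j\le J+K$. That set has null boundary. Hence $U$ contains all of $\mathcal Y$ except for measure $o(1)$.

\smallskip
\emph{Step one: the population survives.}
Fix $x_0\in U$. Let $P_j$ be the set of paths of length $j$ from $x_0$ which stay in $\Omega$ and have no bad pair starting at an even time. These paths are regular. Give such a path the weight $e^{-djm}n_m(x_j)$, and let $Z_j$ be the total weight. We prove by induction that
\begin{equation}\label{grow}
Z_{j+1}\ge cZ_j,
\end{equation}
even if at each step we delete further paths, of total weight at most $cZ_j/2$, together with their descendants.

By \eqref{split} and the definition of $\Omega$, the one-step extensions of $P_j$ have weight at least $2c_0Z_j$. Those with $n_m(x_{j+1})<c_0$ have weight at most $c_0Z_j$. So it suffices to bound two losses by $cZ_j/4$ each: the weight lost to bad pairs, and $e^{-d(j+1)m}\sum\psi(x_{j+1})$.

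By Lemma~\ref{bad}, the first loss is $O(m^4e^{-dm}Z_{j-1})=o(Z_j)$. For $j<J+K$ the second is at most $\varepsilon_0$, while $Z_j\ge c_0c^{J+K}$.

Otherwise put $i=j+1-K>J$. We claim that the proportion of $P_i$ ending in $\mathcal E$ is less than $m^{-2K}$. Indeed, the induction hypothesis gives $\#P_i\ge c_0c^Jm^{-1}e^{dJm}\#P_{i-J}$. If the claim failed, some path in $P_{i-J}$ would have $e^{dJm-m}$ descendants in $P_i$ ending in $\mathcal E$. Proposition~\ref{spread} would then contradict Lemma~\ref{exc}.

A point of $\Omega$ has at most $me^{dm}$ branches. So the descendants in $P_j$ of these exceptional paths have weight $O(m^{-K}Z_i)=o(Z_j)$, and we discard them before extending. For the other paths in $P_i$ we have $x_i\notin\mathcal E$ and $n_R(x_i)\le C_2n_m(x_i)$. They contribute at most $C\varepsilon_0Z_i\le C\varepsilon_0c^{-K}Z_j$ to the second loss. This proves \eqref{grow}.

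By K\"onig's lemma there is an infinite path. Its cylinders shrink to a point of $\bigcap g_i\KK_i$.

\smallskip
\emph{Step two: proof of} (a).
Suppose the dimension is less than $d-\varepsilon$. Cover the intersection by open intervals $I$ with $\sum|I|^{d-\varepsilon}<\varepsilon'$. The cylinder in $\KK_1$ of a path of length $j$ has length $e^{-jm+O(j)}$. Let $j(I)$ be the first $j$ at which all such cylinders are shorter than $I$. At that time, delete the paths whose cylinder meets $I$; there are at most $e^mC^j$ of them.

The weight deleted at time $j$ is at most $\varepsilon'me^m(Ce^{-\varepsilon m})^j$. For large $m$ and small $\varepsilon'$, Step one permits this. We obtain an intersection point outside the cover, which is absurd.

\smallskip
\emph{Step three: reaching open sets of full measure.}
Let $x_0\in U$ be incommensurable, and let $\cT$ be an open set containing almost every point of $\{f>0\}$. We claim that $x_0\gamma\in\cT$ for some $\gamma$.

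We first show that $m$ can be raised during the induction. Extend the definition of a bad pair to determinants up to $e^{(m+1)^2}$; Lemma~\ref{bad} still holds. By incommensurability, the distances in \eqref{dio} have a positive lower bound over the current finite population. Those which are below their threshold at least double every two steps. So eventually all configurations at even times are Diophantine for $m+1$.

After waiting a further $J+K$ steps, replace $m$ by $m+1$. The main term in Step one is unchanged, by the choice of $C_0$. The bounds for the losses involve only the last $J+K$ steps, and their proofs are unaffected if some of these steps have length $m+1$. We can therefore let $m$ tend to infinity.

Let $\cT_m$ be the union of the cubes of side $e^{-m}$ contained in $\cT$. By \eqref{dens}, $\|n_m1_{\cX_0\setminus\cT_m}\|_2\to0$. So once $m$ is large we may replace $\Omega$ by $\Omega\cap\cT_m$, keeping all the properties of $\psi$. The population still survives, which proves the claim.

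\smallskip
\emph{Step four: proof of} (b).
Let $\cT$ be the open set of $x$ such that $x\gamma\in U$ for some $\gamma\in\prod S_i^*z_iS_i^*$. Its complement $\mathcal B$ is closed and invariant under $\prod S_i^*$. By Step three, it suffices to rule out $\int_{\mathcal B}f>0$.

Call $y$ \emph{anchored} if $y_iu_i=u_1$ for some points $u_i\in\KK_i$, and
\[
\pi_{\theta_1}y_i\pi_{\theta_i}^{-1}(z)=\sigma_iz+\tau_i
\]
for some $\sigma_i,\tau_i$ and some points $\theta_i$ of the reversed Cantor sets. The second condition says that $y_i(-1/\theta_i)=-1/\theta_1$, and it holds almost everywhere on $\{f^->0\}$. Hence $U$ contains an anchored point.

If $\int_{\mathcal B}f>0$, there is $x$ such that the translate $x(v)=(g_i+v_1-g_iv_i)_i$ lies in $\mathcal B$ for a set of $v$ of positive $\mu$-measure. Take a small product of cylinders of comparable sizes around a density point of this set. Given an anchored $y$, extend each word by a filler, followed by a suffix which makes $\theta_{w_i}$ close to $\theta_i$. By Lemma~\ref{renew}, fillers of bounded length bring the scales close to $\sigma_i$. Call the resulting tuple $\gamma$.

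If the initial cylinders are small enough, density provides a point $v$ of our set whose digits continue $\gamma$ by long prefixes of the $u_i$. By \eqref{aff}, $x(v)\gamma\in\mathcal B$ is close to $y$. Thus $\mathcal B$ contains every anchored point.

Now take an anchored $y\in U$. Let $w_i$ consist of a long prefix of $u_i$, the word $z_i$, a filler and a long suffix, chosen so that $\theta_{w_i}$ and the scales of $(y,\gamma)$ are close to $\theta_i$ and $\sigma_i$. A small change of the translation parts $\tau_i$ of $y$ gives a point $y'\in U$ such that the offsets of $(y',\gamma)$ are the original $\tau_i$. By (a), $y'$ is anchored, so $y'\in\mathcal B$. But $y'\gamma$ is close to $y$, so $y'\in\cT$. This contradiction proves Theorem~\ref{C}.\qed

\section{Proof of the spreading property}\label{s6}

\subsection{Limit systems}
In this section $M$ is a free unit of time and $\delta=e^{-M}$. A \emph{limit system} is a sequence of parameters $(m,M,J)$ with
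\[
M/m\to\infty,\qquad Jm/M\to\infty,\qquad J\le\sqrt m,
\]
together with random regular paths of length $J$, each with a fixed origin and with Shannon entropy at least $dJm-o(M)$. Limits are taken along an ultrafilter. We write $\lesssim$ for inequality up to a factor $\delta^{-o(1)}$. For random quantities, this is meant with probability tending to one. Note that $m^{O(J)}\lesssim1$.

We measure time in units of $M$, with the endpoint at time $0$, and write $x_s$ for the position at time $s$. The segment between times $s$ and $s+t$ is $\gamma_{s,t}$. Its first word $w_1$ has \emph{direction} $\xi=\xi_{w_1}$.

For a random point $Y$, let $Y[l]$ be the cube of side $\delta^l$ containing it. The letters $H$ and $I$ denote limits of entropy and mutual information divided by $M$. We say that $Z$ \emph{determines} $Y$ if $H(Y|Z)=0$.

The \emph{information} of $Y$ given $Z$ is $-M^{-1}\log\mathbb P(Y|Z)$. Up to $o(1)$ in probability, it decreases under further conditioning, and it is at most $a$ if $Y$ takes $\lesssim\delta^{-a}$ values given $Z$. When such an inequality is an equality for entropies, it is therefore an equality in probability for informations.

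There are at most $(me^{dm})^J$ regular paths from one origin. It follows that the class of limit systems is preserved by changing $M$ by a fixed factor, by stopping at time $s$, and by conditioning on an event of probability bounded below. It also follows that $H(\gamma_{s,t}\,|\,\text{path up to time }s)=dt$.

\begin{lemma}\label{deg}
Given either $x_s[t]$ or $x_{s+t}[t]$, there are $\lesssim\delta^{-dt}$ possible segments $\gamma_{s,t}$. In the first case, for $t'\le t$, at most $\delta^{-d(t-t')-o(1)}$ of them have direction in a given interval of length $\delta^{t'}$. In particular,
\begin{equation}\label{ind}
I\bigl(\gamma_{s,t};\ \text{path up to time }s\ \big|\ x_s[l]\bigr)=0\qquad(l\ge t).
\end{equation}
\end{lemma}
\begin{proof}
Two paths which start in the same cube and use the same words stay within $\delta^{\epsilon-o(1)}$ of each other until time $s+t-\epsilon$. Up to that time, a branch of one is counted by $n_m$ at the other. So there are at most $me^{dm}$ choices per step in all. The final stretch contributes $\delta^{-O(\epsilon)}$, and $\epsilon$ is arbitrary. The backward count uses $n_m^-$ in the same way. An interval of length $\delta^{t'}$ leaves $\lesssim1$ choices for $\gamma_{s,t'}$.
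\end{proof}

\begin{lemma}\label{source}
For $a\ne b$ and $l>0$, the coordinate $g_a^{-1}g_b$ of $x_s$ satisfies $H\bigl((g_a^{-1}g_b)[l]\bigr)>0$.
\end{lemma}
\begin{proof}
Let $t=l/C$ with $C$ large. Condition on the path up to time $s-t$, where we may assume that the configuration is Diophantine. Let $g$ be the coordinate at that time. It suffices to show that $\lesssim1$ words $w_a$ lead to a given cube, since the entropy is then at least $dt$.

Fix one segment leading to the cube. Any other gives matrices $u=\phi_{w_a'}\phi_{w_a}^{-1}$ and $v=\pm\phi_{w_b'}\phi_{w_b}^{-1}$ in $\mathrm{SL}(2,\ZZ)$, of norm $\lesssim\delta^{-t}$, with $\|ug-gv\|\lesssim\delta^{l-t}$.

Suppose that two of the matrices $u$ do not commute. By Cramer's rule, $g$ is within $\delta^{l-O(t)}$ of an exact solution of the two linear equations, and this solution is invertible. Two non-commuting $2\times2$ matrices have scalar commutant, so the solutions form a line. It is spanned by an integer matrix of norm $\delta^{-O(t)}$. For large $C$ this contradicts \eqref{dio}.

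So up to sign the matrices $u$ lie in a cyclic group. If it is finite or hyperbolic, there are $O(M)$ of them. Suppose it is parabolic. The geodesic segments from $i$ to $\phi_{w_a'}i=u\phi_{w_a}i$ project into a fixed compact part of the modular surface, because the digits are bounded. After moving the cusp to $\infty$ by $\Gamma$, they have bounded height, one common endpoint, and other endpoints differing by integers. So there are $O(1)$ of them.
\end{proof}

\subsection{An entropy inequality}
In the cube $x_s[l]$, with base point $(g_i^0)$, write $g_i=\exp(\delta^lX_i)g_i^0$. The \emph{local coordinate} $X=(X_2,\dots,X_k)$ is a bounded quadratic polynomial with values in $\RR^q$. Renormalization pulls it back by $\phi_{w_1}$. The pullback under the affine part of $\phi_{w_1}$ is
\begin{equation}\label{pull}
|w_1|^{-1}X(\xi)+X'(\xi)z+\tfrac12|w_1|X''z^2 .
\end{equation}

Put $h(s,l)=H(x_s[l])$. For $t\le l$ and $\gamma=\gamma_{s,t}$, define
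\[
\Pi_1(l,t)=H\bigl(X(\xi)[t]\ \big|\ x_s[l],\gamma\bigr),\qquad
\Pi_2(l,t)=H\bigl((X(\xi),X'(\xi))[t]\ \big|\ x_s[l],\gamma\bigr).
\]
Take three copies of $\gamma$, independent given the past. By \eqref{ind}, they carry no information on $X$ given $x_s[l]$. By Lemma~\ref{deg}, their directions $\xi_j$ are at mutual distance $\gtrsim1$. The three values $X(\xi_j)$ determine $X$. Moreover, in the basis $(z-\xi_j)^2$, the pair $(X(\xi_j),X'(\xi_j))$ records all the coordinates except the $j$-th. Subadditivity and Han's inequality therefore give
\begin{equation}\label{sub}
\Pi_r(l,t)\ge\tfrac r3\bigl(h(s,l+t)-h(s,l)\bigr),\qquad r=1,2.
\end{equation}

Now let $l\ge3t$, and use the local coordinate of $x_s[l-t]$. By \eqref{pull}, the pair $(x_{s+t}[l],\gamma)$ and the tuple $(x_s[l-t],\gamma,X(\xi)[2t],X'(\xi)[t])$ determine each other. Changing to the local coordinate of $x_s[l]$ is affine up to an error $O(\delta^{2l-t})$ in $G^q$, and $2l-t\ge l+t$. The chain rule gives
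\[
h(s+t,l)+H(\gamma\,|\,x_{s+t}[l])\ge h(s,l-t)+dt+\Pi_2(l-t,t)+\Pi_1(l,t).
\]
By Lemma~\ref{deg} and \eqref{sub},
\begin{equation}\label{heat}
h(s+t,l)\ge\tfrac13\bigl(h(s,l-t)+h(s,l)+h(s,l+t)\bigr).
\end{equation}

Let $3p$ be the infimum of $h(0,1)$ over all limit systems. Counterexamples to Proposition~\ref{spread} would form a limit system with $M=K'm$ and $h(0,1)\le3q-\eta$. \emph{We assume $p<q$ and seek a contradiction.}

Every limit system has $h(s,l)\ge3pl$. Since we may condition on events, the same lower bound holds in probability for the information of $x_s[l]$. By a diagonal argument, the infimum is attained. Applying \eqref{heat} repeatedly with small $t$ then gives $h(s,l)=3pl$ for $s\le-1$ and $l\le|s|$.

Move the origin of time back by an amount tending slowly to infinity. We obtain an \emph{extremal system}, defined for all real $s$, in which $x_s[l]$ has information $3pl$ for all $s$ and $l$. This property survives conditioning on events of probability bounded below. All the inequalities leading to \eqref{heat} are now equalities. Using also \eqref{ind}, for $t'\le t\le l/3$ we get
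\begin{equation}\label{eq}
H\bigl(X(\xi)[t']\ \big|\ x_s[l],\gamma_{s,t}\bigr)=pt',\qquad H(\gamma_{s,t}\,|\,x_{s+t}[l])=dt.
\end{equation}

\subsection{Extremal systems are flat}
\begin{lemma}\label{flat}
The number $p$ is an integer. For $t\le l/3$ there is a label of entropy zero, depending on the path up to time $s+t$, with the following property. The vector $X(\xi)$ lies within $\delta^{t-o(1)}$ of a $p$-dimensional affine subspace of $\RR^q$ which is a function of
\[
\zeta(s,l,t)=(x_s[l],\gamma_{s,t},\text{label}).
\]
\end{lemma}
\begin{proof}
Condition throughout on $x_s[l]$. Take four copies $\gamma^j$ of $\gamma_{s,t}$, independent given the past, and put $V_j=X(\xi_j)[t]$ and $N=\delta^{-pt}$. The informations of the $V_j$ given $\gamma^j$ have mean $pt$, and any three add up to at least $3pt$. So each equals $pt$ in probability. Thus, given $\gamma^j$, the variable $V_j$ is essentially carried by $\lesssim N$ cubes, each of mass $N^{-1}\delta^{o(1)}$.

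Fix $\epsilon>0$. For each $\gamma^1$, consider rectangular boxes with sides in $[\delta^t,1]$ and $\delta^t$-covering number at most $N\delta^{-\epsilon}$. Remove such boxes from the carrier of $V_1$ as long as one of them captures a remaining mass of at least $\delta^\epsilon$. Let $A$ be what is left. We claim that $\mathbb P(V_1\in A)\to0$.

Suppose not. Given $(\gamma^1,\gamma^2,\gamma^3,V_3)$, the triple $(V_1,V_2,\gamma^4)$ has information $2pt+dt$. For a suitable value of the conditioning, there are therefore $\gtrsim\delta^{-dt}$ values of $\gamma^4$, each occurring with $\gtrsim N^2$ pairs $(V_1,V_2)$ such that $V_1\in A$ and $V_2,V_4$ lie in their carriers. By Lagrange interpolation, $V_4$ is an affine function of $V_1+\lambda V_2$, where $\lambda$ is a fixed multiple of $(\xi_4-\xi_1)/(\xi_4-\xi_2)$. Cauchy--Schwarz and Lemma~\ref{deg} now give the hypotheses of Lemma~\ref{add} at scale $\delta^t$. That lemma produces a further box to remove, which proves the claim.

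Let $\epsilon\to0$ slowly, and use the index of the box as the label. A box with sides $\delta^{b_j}$ has covering exponent $\sum_j(t'-b_j)^+$ at scale $\delta^{t'}$. This function of $t'$ is convex, vanishes at $0$, and is at most $pt$ at $t$. By \eqref{eq}, its mean at $t/2$ is at least $pt/2$. Hence it is linear in the limit: exactly $p$ of the $b_j$ tend to $0$, and the others tend to $t$.
\end{proof}

\subsection{The second order obstruction}
Write $x=x_0$ and $\omega=\zeta(-96,96,32)$ together with the whole segment $\gamma_{-96,96}$. Let $w_1$ be the first word of this segment, $\theta=\theta_{w_1}$ and $N_\theta(z)=(1+\theta z)^2$. The field $N_\theta$ is the pullback of the constant field $1$ by $\pi_\theta$. So \eqref{pull} gives, up to $\delta^{96-o(1)}$,
\begin{equation}\label{leaf}
g_i=\exp(V_iN_\theta)\,g_i^\omega ,
\end{equation}
where $g_i^\omega$ depends only on $\omega$ and $|V|\lesssim1$. By \eqref{ind}, \eqref{eq} and Lemma~\ref{flat},
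\begin{equation}\label{leafent}
H(V[l]\,|\,\omega)=pl\quad(l\le32),\qquad\dist(V,a+W)\lesssim\delta^{32},
\end{equation}
where the vector $a$ and the $p$-dimensional linear subspace $W$ depend only on $\omega$.

\begin{lemma}\label{par}
If $3t\le l$ and $l+t\le32$, the subspace attached to $\zeta(0,l,t)$ is parallel to $W$ up to an angle $\lesssim\delta^t$.
\end{lemma}
\begin{proof}
Given $\omega$, $V[l]$ and $\zeta(0,l,t)$, the variable $V[l+t]$ still has entropy $pt$, by \eqref{ind}. By \eqref{leaf}, the value $X(\xi)$ at time $0$ is $\delta^{-l}N_\theta(\xi)V$ plus a constant, up to $\delta^{t-o(1)}$. Here $1\le N_\theta(\xi)\le4$. So $X(\xi)$ lies within $\delta^{t-o(1)}$ of two $p$-planes. If their largest angle is $\delta^b$, it takes $\lesssim\delta^{-(p-1)t-\min(b,t)}$ values. Hence $b\ge t-o(1)$ in probability.
\end{proof}

For $\tau\in\RR^q$ let $\tau^2$ be the coordinatewise square, and put
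\[
\Delta(W)=\max\{\dist(\tau^2,W):\ \tau\in W,\ |\tau|\le1\}.
\]
After conditioning on an event, and keeping the same labels, we may assume that one of the following two cases always holds.

\smallskip
\emph{Case i: $\Delta(W)\ge\delta$.}
Take a second path, independent of the first given $\omega$, and mark its data with a tilde. Put $\tau=\tilde V-V$, so that $\tilde g_i=\exp(\tau_iN_\theta)g_i$ up to a negligible error. Let
\[
\mathcal Z=\bigl(\theta[6],\ \zeta(0,24,8),\ \tau[6],\ \tilde\zeta(0,6,2)\bigr).
\]
We compute $H(\theta[7]\,|\,\mathcal Z)$ in two ways.

Given $x[24]$, the variables $\theta[t]$ and $\gamma_{-t,t}$ determine each other for $t\le8$, because the backward offsets are bounded. So \eqref{eq} gives $H(\theta[7]\,|\,\theta[6],x[24])=d$. The rest of $\mathcal Z$ does not lower this entropy, for the following reasons.
\begin{itemize}
\item The labels have entropy zero, and $\gamma_{0,8}$ adds nothing by \eqref{ind}.
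\item By Lemma~\ref{par}, $\zeta(0,24,8)$ gives $W$ up to $\delta^{8-o(1)}$, so it leaves entropy at most $6p$ to $\tau[6]$. Given the whole first path, $\tau[6]$ still has entropy $6p$. So $\tau[6]$ adds nothing.
\item The preceding data determine $\tilde x[6]$, and then $\tilde\gamma_{0,2}$ adds nothing by \eqref{ind}.
\end{itemize}
Thus $H(\theta[7]\,|\,\mathcal Z)=d$.

On the other hand, given $\mathcal Z$, choose reference values $\theta^0$ and $\tau^0$ within $\delta^{6-o(1)}$ of $\theta$ and $\tau$, with $\dist(\tau^0,W)\lesssim\delta^8$. Put $N=N_{\theta^0}$ and $\dot N=2z(1+\theta^0z)$, the derivative in $\theta$. One has $[N,\dot N]=\pm2N$, the sign depending on conventions. Differentiating the exponential shows that, up to a known vector and an error $\lesssim\delta^{12}$, the local coordinate of $\tilde x$ satisfies
\[
\delta^6\tilde X=(\tau-\tau^0)N+(\theta-\theta^0)\bigl(\tau^0\dot N\pm(\tau^0)^2N\bigr).
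\]
Evaluate at the direction $\tilde\xi$ and reduce modulo $W$. By Lemmas~\ref{flat} and~\ref{par}, the left side is known up to $\delta^{8-o(1)}$. On the right, only the term in $(\tau^0)^2$ remains. Hence $\mathcal Z$ gives $(\theta-\theta^0)\dist((\tau^0)^2,W)$ up to $\delta^{8-o(1)}$.

By \eqref{leafent}, $\tau$ has full entropy on $W$ at every scale $\delta^\epsilon$. Sublevel sets of a normalized quadratic polynomial have polynomially small measure, so $\dist((\tau^0)^2,W)\gtrsim\Delta(W)\ge\delta$. Therefore $H(\theta[7]\,|\,\mathcal Z)=0$, contradicting $d>0$.

\smallskip
\emph{Case ii: $\Delta(W)<\delta$.}
The zeros of $\Delta$ on the Grassmannian are subalgebras of $\RR^q$. As $p<q$, each lies in a hyperplane $\{\tau_a=\tau_b\}$ with $1\le a<b\le k$, where $\tau_1=0$. By the \L ojasiewicz inequality, $W$ is within $O(\delta^l)$ of lying in such a hyperplane, for a fixed $l\in(0,1]$. After conditioning again, $a$ and $b$ are fixed. By \eqref{leaf}, $\omega$ determines $P=(g_a^{-1}g_b)[l]$.

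Take three copies $\omega_j$ of $\omega$, independent given $x[24]$. By \eqref{eq} and Lemma~\ref{deg}, the numbers $\theta_j$ are at mutual distance $\gtrsim1$. Let $\epsilon=l/n$ with $n$ a large integer, and put $\Xi=(\theta_j[\epsilon])_j$, which has entropy at most $3\epsilon$.

For $l'=\epsilon,2\epsilon,\dots,l-\epsilon$, expand the local coordinate of $x$ in $x[l']$ as $\sum_jY_jN_{\theta_j}$, to precision $\delta^\epsilon$. Given $x[l']$ and $\Xi$, formula \eqref{leaf} shows that $\omega_j$ determines $P$ and the two $Y_i$ with $i\ne j$. The inequality $H(Y_1,Y_2,Y_3)\ge\sum_jH(Y_j\,|\,Y_i,\,i\ne j)$ therefore gives
\[
H\bigl(x[l'+\epsilon]\ \big|\ x[l'],P,\Xi\bigr)\ge\sum_{j=1}^3H\bigl(x[l'+\epsilon]\ \big|\ x[l'],\omega_j,\Xi\bigr).
\]
Summing over $l'$ and using \eqref{leafent}, we get $H(x[l]\,|\,P)\ge3pl-O(\epsilon)$. But $H(x[l])=3pl$, and $x[l]$ determines $P$. So $H(P)=0$, contradicting Lemma~\ref{source}.

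Both cases are impossible, and Proposition~\ref{spread} is proved.\qed

\appendix
\section{An additive lemma}
Here $\varrho\to0$, and $\lesssim$ hides factors $\varrho^{-o(1)}$. Sets are discretized at scale $\varrho$, and $u\approx v$ means $|u-v|\lesssim\varrho$.

We use Bourgain's Fourier decay theorem \cite[Theorem 7]{Bou}, in the form \cite[Proposition 3.2]{BD}. For each $d'>0$ there are $r$ and $\epsilon_1,\epsilon_2>0$ with the following property. Suppose that $2r$ probability measures on $[1/2,2]$ give mass $O(s^{d'})$ to all intervals of length $s\in[|\zeta|^{-1},|\zeta|^{-\epsilon_1}]$. Then their multiplicative convolution has Fourier transform $O(|\zeta|^{-\epsilon_2})$ at $\zeta$.

\begin{lemma}\label{add}
Let $A,A'\subset\RR^q$ be bounded sets with $\lesssim N$ points. Let $\Lambda$ be a finite family of reals with $|\lambda|^{\pm1}\lesssim1$, of which a proportion $\lesssim s^d$ lies in any interval of length $s\ge\varrho$. Suppose that for each $\lambda\in\Lambda$, the equation $a_1-a_2\approx\lambda(a_1'-a_2')$ has $\gtrsim N^3$ solutions in $A^2\times A'^2$. Then some rectangular box, with sides in $[\varrho,1]$ and covering number $\lesssim N$, contains $\gtrsim N$ points of $A$.
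\end{lemma}
\begin{proof}
Repeated use of the Balog--Szemer\'edi--Gowers theorem \cite{TV} splits $A$ into $\lesssim1$ pieces, each of size $\gtrsim N$ and with difference set of size $\lesssim N$, and a remainder of negligible additive energy. By Cauchy--Schwarz and pigeonholing, we may replace $A$ by one piece and $\Lambda$ by a proportion $\gtrsim1$ of itself. We may also assume $\Lambda\subset\lambda_0[1,2]$. By Pl\"unnecke's inequality, $nA-nA$ has $\lesssim N$ points for each fixed $n$.

Let $P$ and $P'$ be the sets of differences with $\gtrsim N$ representations in $A$ and in $A'$. They have $\lesssim N$ points, and each $\lambda$ gives $\gtrsim N$ pairs $(v,v')\in P\times P'$ with $v\approx\lambda v'$. In this labelled bipartite graph, pass to a subgraph in which every vertex sees a proportion $\gtrsim1$ of the labels. Its vertex set $P_0\subset P$ can be taken of size $\gtrsim N$.

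Follow $n$ walks of length $2r$ from $v\in P_0$. We find that $zv$ is within $\varrho^{1-o(1)}$ of $nA-nA$ for a proportion $\gtrsim1$ of the sums
\[
z=\sum_{j=1}^n\prod_{i=1}^r\lambda_{j,2i}/\lambda_{j,2i-1}.
\]
Apply Bourgain's theorem with $d'=d/2$ at frequencies between $\varrho^{-o(1)}$ and $\varrho^{-1}$. For $n>1/\epsilon_2$, the law of $z$ gives mass $\lesssim\varrho$ to intervals of length $\varrho$. So each $v\in P_0$ has $\gtrsim\varrho^{-1}$ such multipliers $z$ which are $\varrho$-separated.

Choose $v_1,\dots,v_q\in P_0$ successively, each maximizing its distance $s_j$ from the span of the previous ones. In the associated orthonormal basis, $P_0$ lies in a box $B$ with sides $2\max(s_j,\varrho)$. The matrix of the $v_j$ is triangular, so the sums $\sum z_jv_j$ take $\gtrsim\prod\max(1,s_j/\varrho)$ separated values. They lie near $qnA-qnA$. Hence $B$ has covering number $\lesssim N$.

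Finally, $\gtrsim N^2$ pairs of points of $A$ have their difference in $P_0\subset B$. So a translate of $B$ contains $\gtrsim N$ points of $A$. Cut it into boundedly many boxes with sides at most $1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ARW} A. Algom, F. Rodriguez Hertz, Z. Wang, \emph{Absolutely continuous convolutions and projections of fractal measures}, arXiv:2609.36035.
\bibitem{BH} T. B\'enard, W. He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, preprint (2024).
\bibitem{Bou} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. 112 (2010).
\bibitem{BD} J. Bourgain, S. Dyatlov, \emph{Fourier dimension and spectral gaps for hyperbolic surfaces}, Geom. Funct. Anal. 27 (2017).
\bibitem{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss, S. Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. 24 (2011).
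\bibitem{BFS} R. Broderick, L. Fishman, D. Simmons, \emph{Quantitative results using variants of Schmidt's game}, Acta Arith. 188 (2019).
\bibitem{Cas} J. W. S. Cassels, \emph{On a result of Marshall Hall}, Mathematika 3 (1956).
\bibitem{Dav} H. Davenport, \emph{A note on Diophantine approximation (II)}, Mathematika 11 (1964).
\bibitem{EMM} H. Erazo, C. Matheus, C. G. Moreira, \emph{Boundary of the Lagrange and Markov spectra near Hall's ray}, arXiv:2611.27731.
\bibitem{Hall} M. Hall, \emph{On the sum and product of continued fractions}, Ann. of Math. 48 (1947).
\bibitem{Hen} D. Hensley, \emph{Continued fraction Cantor sets, Hausdorff dimension, and functional analysis}, J. Number Theory 40 (1992).
\bibitem{HS} M. Hochman, P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012).
\bibitem{Jen} O. Jenkinson, \emph{On the density of Hausdorff dimensions of bounded type continued fraction sets: the Texan conjecture}, Stoch. Dyn. 4 (2004).
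\bibitem{LM} E. Lindenstrauss, A. Mohammadi, \emph{Polynomial effective density in quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$}, Invent. Math. 231 (2023).
\bibitem{Mor} C. G. Moreira, \emph{Geometric properties of the Markov and Lagrange spectra}, Ann. of Math. 188 (2018).
\bibitem{MY} C. G. Moreira, J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001).
\bibitem{Naud} F. Naud, \emph{Expanding maps on Cantor sets and analytic continuation of zeta functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).
\bibitem{Rat} M. Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. 63 (1991).
\bibitem{Sch} W. M. Schmidt, \emph{On badly approximable numbers and certain games}, Trans. Amer. Math. Soc. 123 (1966).
\bibitem{TV} T. Tao, V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.
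\bibitem{Yam} K. Yamada, \emph{Intervals in the Lagrange and Markov spectra}, arXiv:2612.39774.
\end{thebibliography}
\end{document}
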